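\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Lifetime of mKdV breathers]{Lifetime of mKdV breathers under perturbations of the nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study breathers of the modified Korteweg--de Vries (mKdV) equation after a small term $\eps g(u)_x$ is added to the equation. We prove that every right-moving breather survives for times of order $\eps^{-2}$, and that its internal parameters follow an explicit system of ODEs driven by the emitted radiation. For the symmetric perturbation $\eps|u|u_x$, where simulations have suggested stable breathers, we prove that the radiation rate is never zero. The time scale $\eps^{-2}$ is then sharp: the breather loses mass, accelerates, and is driven toward the double pole limit. For this equation with small $\eps\neq0$ we also rule out exact breathers of bounded period near any mKdV breather, whatever its velocity.
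\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the fate of a breather of the mKdV equation
\begin{equation}\label{mkdv}
u_t+u_{xxx}+u^2u_x=0,\qquad x\in\R,
\end{equation}
when integrability is broken. A breather is a solution that is \emph{localized in space} and \emph{periodic in time} up to a translation. Each harmonic of its oscillation resonates with a linear wave, so a breather can exist only if none of these waves is emitted.

The breathers of \eqref{mkdv} go back to Wadati \cite{W}. Alejo and Mu\~noz proved their orbital stability in $H^2$ \cite{AM1} and in $H^1$ \cite{AM2}, and the asymptotic stability of those moving to the right \cite{AM2}. Sums of breathers are treated in \cite{Sem}, resolution into solitons and breathers in \cite{CL}, and Gardner breathers in \cite{A}. All of these works concern integrable equations. For other nonlinearities, non-existence is known for standing breathers under sign or smallness conditions \cite{MP}, and for breathers of a prescribed form \cite{FFMP}.

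We consider real solutions of
\begin{equation}\label{pert}
u_t+\big(u_{xx}+\tfrac13u^3+\eps g(u)\big)_x=0,\qquad g(0)=g'(0)=0,\quad g'\text{ locally Lipschitz}.
\end{equation}
The main example is $g(u)=\frac12|u|u$, that is,
\begin{equation}\label{abs}
u_t+u_{xxx}+u^2u_x+\eps|u|u_x=0.
\end{equation}
Breather-like waves in equations with such symmetric nonlinearities were observed in \cite{FRRSY,SKP}. Haight, Roudenko, Son and Yang \cite{HRSY} found numerically that mKdV breathers withstand perturbations of the data and of the nonlinearity. In their simulation of \eqref{abs} the local mass levels off, which they take as evidence for the conjecture that KdV-type equations with symmetric potentials have breathers.

Our aim is to prove this robustness, to find how long it lasts, and to decide whether the mKdV breathers continue to true breathers of \eqref{abs}.

\smallskip
{\it The radiation law.} For $\alpha,\beta>0$ put
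\[
K=\alpha^2+\beta^2,\qquad v=\beta^2-3\alpha^2,\qquad \omega=2\alpha K,\qquad \vartheta=\alpha y-\theta,
\]
\[
B=B(y;\alpha,\beta,\theta)=2\sqrt6\,\partial_y\arctan\frac{\beta\sin\vartheta}{\alpha\cosh\beta y}.
\]
The mKdV breather is $B_{\alpha,\beta}(x,t)=B(x-vt;\alpha,\beta,\omega t)$. Let $P(\mu)=\mu^2+2\beta\mu+K$ and
\begin{equation}\label{p}
p(\mu)=\frac{\alpha^2\big[(\mu^2+K)\cosh\beta y-2\beta\mu\sinh\beta y\big]^2+\beta^2\big[(\mu^2-K)\sin\vartheta-2\alpha\mu\cos\vartheta\big]^2}{\alpha^2\cosh^2\beta y+\beta^2\sin^2\vartheta}.
\end{equation}
Since $k^3+vk-\omega=(k-2\alpha)(k^2+2\alpha k+K)$, for each integer $n\ne0$ the resonance condition
\[
k^3+vk=n\omega
\]
has exactly one real root $k_n$. It satisfies $|k_n|\ge2\alpha$, so $3k_n^2+v>0$. Define
\begin{equation}\label{mn}
m_n=\frac1{2\pi}\int_0^{2\pi}\!\!\int_\R e^{i(k_ny+n\theta)}\,p(ik_n)\,\partial_yg(B)\,dy\,d\theta,\qquad
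\Lambda_n=\frac{2|m_n|^2}{(3k_n^2+v)\,|P(ik_n)|^4},
\end{equation}
and $\Lambda=\sum_{n\ge1}\Lambda_n$. We will see that $\eps^2\Lambda_n$ is the mass radiated per unit time by the $n$-th harmonic. Let $(\bar\alpha,\bar\beta)(\tau)$, $0\le\tau<\tau_*$, be the maximal solution in $(0,\infty)^2$ of
\begin{equation}\label{ode}
\frac{d\alpha}{d\tau}=-\frac1{48\alpha\beta}\sum_{n\ge1}(k_n^2+\beta^2-\alpha^2)\Lambda_n,\qquad \frac{d\beta}{d\tau}=-\frac{\Lambda}{24},
\end{equation}
with initial value $(\alpha_0,\beta_0)$. Let $\mathcal O$ be the set of all space and time translates of $B_{\alpha_0,\beta_0}$.

\smallskip
{\it Main results.} The first theorem holds for every $g$ as in \eqref{pert}.

\begin{theorem}\label{T1}
Let $v_0=\beta_0^2-3\alpha_0^2>0$, $0<b\le\sqrt{v_0}/5$ and $0<\tau_1<\tau_*$. There are $C,c,\eta_0>0$ with the following property. Suppose that $0<|\eps|\le\eta_0$ and
\[
\eta:=\big\|(1+e^{bx})\big(u_0-B_{\alpha_0,\beta_0}(\cdot,0)\big)\big\|_{H^1}\le\eta_0 .
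\]
Then for $0\le t\le\tau_1\eps^{-2}$ the solution of \eqref{pert} with data $u_0$ has the form
\begin{equation}\label{dec}
u(x,t)=B\big(y;\alpha(t),\beta(t),\theta(t)\big)+z(y,t),\qquad y=x-X(t),
\end{equation}
where, with $\tau=\eps^2t$,
\begin{gather}
\|e^{by}z\|_{H^1}+|\dot X-v|+|\dot\theta-\omega|\le C(\eta e^{-ct}+|\eps|),\label{T1a}\\
|\alpha(t)-\bar\alpha(\tau)|+|\beta(t)-\bar\beta(\tau)|+\Big|\|z\|_{L^2}^2-24\big(\beta_0-\bar\beta(\tau)\big)\Big|\le C(\eta+|\eps|^{1/2}).\label{T1b}
\end{gather}
Moreover, uniformly on this time interval as $\eta,\eps\to0$,
\begin{equation}\label{T1c}
24\big(\beta_0-\bar\beta(\tau)\big)-o(1)\le\dist_{L^2}(u(t),\mathcal O)^2\le\dist_{H^1}(u(t),\mathcal O)^2\le C\tau+o(1).
\end{equation}
\end{theorem}

The data $A\,B_{\alpha_0,\beta_0}(\cdot,0)$ with $A$ near $1$ are admissible. The slow time $\tau_1$ need not be small, so neither need the radiated mass.

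\begin{theorem}\label{T2}
Let $g(u)=\frac12|u|u$. Then $\Lambda(\alpha,\beta)>0$ for all $\alpha,\beta>0$. Every solution of \eqref{ode} has $\tau_*<\infty$. Its velocity $v$ is strictly increasing, and as $\tau\to\tau_*$,
\[
\bar\alpha(\tau)\downarrow0,\qquad \bar\beta(\tau)\downarrow\beta_*,\qquad \frac{\beta_0^3}{\alpha_0^2+\beta_0^2}\le\beta_*<\beta_0 .
\]
\end{theorem}

Thus in \eqref{abs} a right-moving breather departs from its orbit like $|\eps|\sqrt t$, and its lifetime is exactly of order $\eps^{-2}$. Having radiated less than a quarter of its mass, it approaches $\alpha=0$. This is the double pole limit, which separates breathers from soliton--antisoliton pairs.

The last theorem has no restriction on the velocity.

\begin{theorem}\label{T3}
Suppose that $\Lambda(\alpha,\beta)>0$, as is always the case for \eqref{abs}. For every $T_1>0$ there is $\eta>0$ such that, for $0<|\eps|\le\eta$, equation \eqref{pert} has no solution $u\in C(\R;H^1)$ with
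\[
\sup_{0\le t\le T_1}\|u(t)-B_{\alpha,\beta}(t)\|_{H^1}\le\eta\qquad\text{and}\qquad u(x,t+T)\equiv u(x-L,t)
\]
for some $T\in(0,T_1]$ and $L\in\R$.
\end{theorem}

So the conjectured breathers of \eqref{abs} cannot be obtained by continuation from mKdV.

\smallskip
{\it Earlier ideas used here.} Exponential weights come from Kato \cite{K} and Pego and Weinstein \cite{PW}. Combining them with a linearized B\"acklund transformation is an idea of Mizumachi and Pego \cite{MiP}. Computing radiation with squared eigenfunctions is classical in formal perturbation theory \cite{Kaup,KM}, and \eqref{mn} is a Fermi golden rule in the sense of \cite{SW}. Theorem \ref{T3} is a counterpart of the non-persistence results for sine-Gordon breathers \cite{BMW,D}.

Section \ref{S2} collects the linear tools, and Section \ref{S3} analyzes the system \eqref{ode}. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections \ref{S4}, \ref{S5} and \ref{S6}.

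\section{Review of breathers and the linearized mKdV flow}\label{S2}

The mass and energy of the breather are (see \cite{AM1}, or \cite{HRSY} for this normalization)
\[
M[B]=\int B^2=24\beta,\qquad E[B]=\int\big(\tfrac12B_y^2-\tfrac1{12}B^4\big)=-4\beta v .
\]
With $\cA=\partial_y^3-v\partial_y$, the profile solves
\begin{equation}\label{prof}
\omega B_\theta+\cA B+B^2B_y=0 .
\end{equation}

\subsection{Weighted spaces and the Cauchy problem}
Let $H^j_s$ be the space with norm $\|w\|_{j,s}=\|e^{sy}w\|_{H^j}$. The symbol of $e^{sy}(\partial_y^3-\tilde v\partial_y)e^{-sy}$ has real part $s(3k^2+\tilde v-s^2)$. Hence, if $s>0$, $\tilde v(t)\ge2s^2$ and $w_t-\tilde vw_y+w_{yyy}=R$, then
\begin{equation}\label{par}
\frac d{dt}\|w\|_{j,s}^2+c\|w\|_{j+1,s}^2\le C\|R\|_{j-1,s}^2 .
\end{equation}

Write $f(u)=\frac13u^3+\eps g(u)$, $G(u)=\int_0^uf$ and $e(u)=\frac12u_x^2-G(u)$. We may assume that $g'$ and $g''$ are bounded. Indeed, after modifying $g$ outside a large interval, mass and energy give for small $\eps$ an $H^1$ bound that does not depend on the modification.

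For $u_0\in H^1\cap H^1_b$ there is a unique solution
\[
u\in L^\infty(\R_+;H^1)\cap C(\R_+;H^1_s)\cap L^2_{loc}(\R_+;H^2_s),\qquad 0<s\le b.
\]
It conserves $M$, and $\int e(u(t))\le\int e(u_0)$. This follows by Kato's method \cite{K}. Smooth approximations of $g$ and $u_0$ give global solutions bounded in $H^1$. Estimate \eqref{par} with $j=1$, in a uniformly moving frame, bounds them in the weighted spaces. The same estimate with $j=0$, applied to differences, gives convergence and uniqueness. This is the solution meant in Theorem \ref{T1}.

\subsection{Squared eigenfunctions}
Let $\sigma_1,\sigma_3$ be the Pauli matrices and $J=\sigma_3\sigma_1$. For a real function $q(x,t)$ and $\mu\in i\R$, the Lax matrices
\[
U=\tfrac\mu2\sigma_3+qJ,\qquad V=-(\mu^2+2q^2)U-q_{xx}J-\mu q_x\sigma_1
\]
satisfy
\begin{equation}\label{zc}
U_t-V_x+[U,V]=(q_t+q_{xxx}+6q^2q_x)J .
\end{equation}
Note that $U$ is skew-Hermitian and traceless.

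\begin{lemma}\label{Lpsi}
Let $q=B_{\alpha,\beta}/\sqrt6$, $\xi=\mu x-\mu^3t$ and $\psi=e^\xi p(\mu)$, evaluated at $y=x-vt$, $\theta=\omega t$. Then $\psi=\phi_1^2+\phi_2^2$ for a solution $\phi$ of $\phi_x=U\phi$, $\phi_t=V\phi$. Moreover,
\begin{equation}\label{adj}
\psi_t+\psi_{xxx}+B^2\psi_x=0,\qquad\text{and}\qquad \psi_{xx}=\mu^2\psi\ \text{ wherever }B=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $F=\alpha\cosh\beta y+i\beta\sin\vartheta$. Direct computation gives
\begin{equation}\label{Fid}
iq=F_y/F-\bar F_y/\bar F,\qquad 4\big(|F_y|^2-F_{yy}\bar F\big)=K(F^2-\bar F^2).
\end{equation}
Define $\phi_\pm=\phi_1\pm i\phi_2$ by
\[
\phi_+=e^{\xi/2}\,\frac{\mu^2F-2\mu F_y+K\bar F}{F},\qquad \phi_-=e^{\xi/2}\,\frac{\mu^2\bar F-2\mu\bar F_y+KF}{\bar F}.
\]
Then $\phi_+\phi_-=\psi$. The equation $\phi_x=U\phi$ reads $\partial_x\phi_\pm=\frac\mu2\phi_\mp\mp iq\phi_\pm$. Its terms of order $\mu^3$ agree. Those of order $\mu^2$ and $\mu^0$ agree by the first identity in \eqref{Fid}, and those of order $\mu$ by the second.

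By \eqref{zc}, the vector $\phi_t-V\phi$ also solves the $x$-equation, so its length does not depend on $x$. It tends to $0$ as $x\to-\infty$, hence it vanishes.

The two equations give
\begin{gather*}
\psi_{xx}=\mu^2\psi+4\mu q\phi_1\phi_2,\qquad \psi_{xxx}=(\mu^2-4q^2)\psi_x+4\mu q_x\phi_1\phi_2,\\
\psi_t=-(\mu^2+2q^2)\psi_x-4\mu q_x\phi_1\phi_2,
\end{gather*}
and \eqref{adj} follows.
\end{proof}

\subsection{Reduction to the Airy flow}
Write $p(\mu)=\sum_{j=0}^4p_j\mu^j$, so that $p_4=1$ and $p_0=K^2$. Define
\begin{equation}\label{D}
\cD z=\sum_{j=0}^4(-\partial_y)^j(p_jz),\qquad\text{so that}\qquad\int e^{\mu y}\,\cD z\,dy=\int e^{\mu y}p(\mu)\,z\,dy .
\end{equation}
As $y\to\pm\infty$, the coefficients of $\cD$ converge to those of $\cD_\pm=P(\pm\partial_y)^2$. The differences are $O(e^{-\beta|y|})$, together with their derivatives in $y$ and in the parameters. The roots of $P$ are $-\beta\pm i\alpha$, so $\cD_\pm:H^j_s\to H^{j-4}_s$ are isomorphisms for $|s|<\beta$. Let
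\[
\mathcal T=\operatorname{span}\{B_y,B_\theta,B_\alpha,B_\beta\},
\]
where single subscripts denote partial derivatives.

\begin{lemma}\label{LD}
We have
\begin{equation}\label{int}
\cD\,(\omega\partial_\theta+\cA+\partial_yB^2)=(\omega\partial_\theta+\cA)\,\cD ,
\end{equation}
where $\partial_yB^2$ is the operator $z\mapsto(B^2z)_y$. The space $\mathcal T$ has dimension $4$ and equals $\ker\cD$. If $0<b<\beta$ and $z\in H^1_b$ is $L^2$-orthogonal to $\mathcal T$, then
\begin{equation}\label{coer}
\|z\|_{1,b}\le C\|\cD z\|_{-3,b},
\end{equation}
locally uniformly in the parameters.
\end{lemma}

\begin{proof}
Let $z(y,t)$ be a test function and $\theta=\omega t$. By \eqref{adj} and \eqref{D},
\[
\int e^\xi\,\cD(\partial_t+\cA+\partial_yB^2)z\,dy=\frac d{dt}\int\psi z\,dy=\frac d{dt}\int e^\xi\,\cD z\,dy=\int e^\xi(\partial_t+\cA)\cD z\,dy .
\]
Since $\mu\in i\R$ is arbitrary, this proves \eqref{int}.

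Differentiate \eqref{prof}. The operator $\omega\partial_\theta+\cA+\partial_yB^2$ annihilates $B_y$ and $B_\theta$, and maps $B_\alpha$ and $B_\beta$ into their span. By the Fourier transform, $\omega\partial_\theta+\cA$ is injective on functions that are periodic in $\theta$ and Schwartz in $y$. So \eqref{int} gives first $\cD B_y=\cD B_\theta=0$, and then $\cD B_\alpha=\cD B_\beta=0$.

As $y\to+\infty$ we have $B=\im W+O(e^{-3\beta y})$, where $W=c(\alpha,\beta)e^{(i\alpha-\beta)y-i\theta}$ and $c(\alpha,\beta)\neq0$. This expansion can be differentiated. The four derivatives multiply $W$ by $i\alpha-\beta$, $-i$, $iy+O(1)$ and $-y+O(1)$, so they are linearly independent. They therefore span the kernel of the fourth-order operator $\cD$.

Take a smooth partition $\chi_++\chi_-=1$ with $\chi_\pm$ supported in $\pm y\ge-1$. Then $\cD_\pm\chi_\pm-\chi_\pm\cD$ has order three and decaying coefficients, so it is compact from $H^1_b$ to $H^{-3}_b$. Hence \eqref{coer} holds for all $z$ up to a compact term. The usual compactness argument removes that term on a closed complement of the kernel. Uniformity follows from continuity in the parameters.
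\end{proof}

\section{Evolution of the breather parameters}\label{S3}

The emitted wave will turn out to be $\eps\zeta$, where
\begin{equation}\label{zeta}
\zeta(y;\alpha,\beta,\theta)=\sum_{n\ne0}A_ne^{i(k_ny+n\theta)},\qquad A_n=-\frac{\overline{m_n}}{(3k_n^2+v)P(-ik_n)^2}.
\end{equation}
Here $k_{-n}=-k_n$, $A_{-n}=\overline{A_n}$ and $\Lambda_n=2(3k_n^2+v)|A_n|^2$.

\begin{lemma}\label{LA}
Locally uniformly in $(\alpha,\beta)$, we have $|A_n|\lesssim|n|^{-7/3}$ and $|\nabla_{\alpha,\beta}A_n|\lesssim|n|^{-4/3}$. In particular, the vector field in \eqref{ode} is $C^1$.
\end{lemma}

\begin{proof}
We have $|k_n|\asymp|n|^{1/3}$ and $|\nabla k_n|\lesssim|n|^{1/3}$. Integration by parts in $y$ gives
\[
A_n=\iint e^{-i(k_ny+n\theta)}\,W_n\,g(B)\,dy\,d\theta,\qquad W_n=\frac{(\partial_y-ik_n)p(-ik_n)}{2\pi(3k_n^2+v)P(-ik_n)^2}.
\]
The function $W_n$ and its derivatives in $\alpha,\beta,\theta$ are $O(|n|^{-1/3})$. The function $g(B)$ has two $\theta$-derivatives bounded by $Ce^{-\beta|y|}$, and $\nabla_{\alpha,\beta}\,g(B)$ has one. Integrating by parts in $\theta$ as often as this allows gives both bounds.
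\end{proof}

System \eqref{ode} is equivalent to the balance laws
\begin{equation}\label{bal}
\frac d{d\tau}(24\beta)=-\sum_{n\ge1}\Lambda_n,\qquad \frac d{d\tau}(-4\beta v)=-\frac12\sum_{n\ge1}k_n^2\Lambda_n .
\end{equation}

\begin{lemma}\label{Lode}
Along \eqref{ode}, $\alpha$ and $\beta$ are nonincreasing and $v$ is nondecreasing, strictly so where $\Lambda>0$. Also $\beta\ge\beta_0^3/(\alpha_0^2+\beta_0^2)$. If $v_0>0$, then
\begin{equation}\label{mv}
24(\beta_0-\beta)<8\sqrt v .
\end{equation}
\end{lemma}

\begin{proof}
From \eqref{ode} we compute
\[
\frac{dv}{d\tau}=\frac1{24\beta}\sum_{n\ge1}(3k_n^2+v)\Lambda_n,\qquad \frac d{d\tau}\frac K{\beta^3}=-\frac1{24\beta^4}\sum_{n\ge1}(k_n^2-4\alpha^2)\Lambda_n .
\]
As $k_n\ge2\alpha$, the monotonicity claims follow, and $1/\beta<K/\beta^3\le(\alpha_0^2+\beta_0^2)/\beta_0^3$.

If $v_0>0$, this gives $K<\frac43\beta^3/\beta_0$ and $\beta>\frac34\beta_0$. Therefore
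\[
v=4\beta^2-3K>4\beta^2(\beta_0-\beta)/\beta_0\ge9(\beta_0-\beta)^2 .\qedhere
\]
\end{proof}

By \eqref{mv}, the radiation is too light to form a soliton that could overtake the breather. We use this through the following inequality.

\begin{lemma}\label{LGN}
Let $a>0$, $z\in L^2$ and $Z=e^{ay}z\in H^1$. Then
\[
\int z^2Z^2\le\tfrac23\|z\|_{L^2}^2\|Z\|_{L^2}\|Z_y\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Let $m=\|z\|_{L^2}^2$ and $\lambda(y)=\int_y^\infty z^2$. Integrating by parts, $\int z^2Z^2=2\int(\lambda-\frac m3)ZZ_y$ and
\[
\int\Big(\lambda-\frac m3\Big)^2Z^2=\frac{m^2}9\int Z^2+\frac{2a}3\int\lambda^2(\lambda-m)e^{2ay}\le\frac{m^2}9\int Z^2 .
\]
Now apply the Cauchy--Schwarz inequality.
\end{proof}

\section{Perturbations of right-moving breathers}\label{S4}

Here we prove Theorem \ref{T1}. Let $a=b/2$. By Lemma \ref{Lode}, the arc $(\bar\alpha,\bar\beta)([0,\tau_1])$ has a compact neighborhood $\mathcal K\subset(0,\infty)^2$ on which
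\begin{equation}\label{Kset}
v\ge16b^2\quad(\text{hence }\beta\ge4b),\qquad 24(\beta_0-\beta)\le8.5\sqrt v .
\end{equation}
Constants may depend on $g$, $b$, $\tau_1$ and $\mathcal K$. We fix a small $\eta_1>0$ first, and then take $\eta_0\ll\eta_1$.

\subsection{Parameter tracking}
The implicit function theorem gives a decomposition \eqref{dec} with $C^1$ parameters and $z\perp\mathcal T$, because the Gram matrix of $B_y,B_\theta,B_\alpha,B_\beta$ is invertible. Set
\[
N=\|z\|_{1,a}+\|z\|_{1,b},\qquad \rho=|\dot X-v|+|\dot\theta-\omega|+|\dot\alpha|+|\dot\beta| .
\]
Initially $N+|\alpha-\alpha_0|+|\beta-\beta_0|\lesssim\eta$. We work on the largest interval $[0,t_*]\subset[0,\tau_1\eps^{-2}]$ on which $N\le\eta_1$ and $(\alpha,\beta)\in\mathcal K$. There $\|z\|_{H^1}\le C$. Conservation of mass and \eqref{Kset} give
\begin{equation}\label{zmass}
\|z\|_{L^2}^2=24(\beta_0-\beta)+O(\eta+N)\le9\sqrt v .
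\end{equation}

By \eqref{prof}, the remainder solves
\begin{equation}\label{zeq}
z_t-\dot Xz_y+z_{yyy}+\big(B^2z+\mathcal N+\eps g(B)\big)_y=\mathcal M,
\end{equation}
where
\begin{align*}
\mathcal N&=Bz^2+\tfrac13z^3+\eps\big(g(B+z)-g(B)\big),\\
\mathcal M&=(\dot X-v)B_y-(\dot\theta-\omega)B_\theta-\dot\alpha B_\alpha-\dot\beta B_\beta .
\end{align*}
Differentiate the orthogonality conditions, insert \eqref{zeq}, and move all derivatives onto the localized functions in $\mathcal T$. This gives $\rho\lesssim|\eps|+(1+\rho)\|z\|_{0,b}$, and so
\begin{equation}\label{rho}
\rho\lesssim|\eps|+\|z\|_{0,b}.
\end{equation}

\subsection{Weighted bounds}
{\it The weight $a$.} Multiply \eqref{zeq} by $e^{2ay}z$ and put $Z=e^{ay}z$. After integration by parts, the terms $B^2z+Bz^2$ contribute at most $C\int e^{2ay-\beta|y|}z^2\le C\|z\|_{0,b}^2$. Hence, with $L^2$ norms for $Z$,
\[
\frac12\frac d{dt}\|Z\|^2+a\Big[3\|Z_y\|^2+(\dot X-a^2)\|Z\|^2-\frac12\int z^2Z^2\Big]\lesssim\|z\|_{0,b}^2+(|\eps|+\rho)\|Z\| .
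\]
By Lemma \ref{LGN} and \eqref{zmass},
\[
\frac12\int z^2Z^2\le3\sqrt v\,\|Z\|\|Z_y\|\le\frac52\|Z_y\|^2+\frac{9v}{10}\|Z\|^2.
\]
Since $a^2\le v/64$ and $\rho$ is small, the bracket is coercive. Thus
\begin{equation}\label{e1}
\frac d{dt}\|z\|_{0,a}^2+c\|z\|_{1,a}^2\lesssim\eps^2+\|z\|_{0,b}^2 .
\end{equation}
Estimate \eqref{par} with $j=1$ also gives
\begin{equation}\label{e2}
\frac d{dt}\|z\|_{1,a}^2\lesssim\eps^2+\|z\|_{1,a}^2+\|z\|_{0,b}^2 .
\end{equation}

{\it The weight $b$.} Put $Y=\cD z$ and $h=\cD\,\partial_yg(B)$. Since $\cD\mathcal M=0$, identity \eqref{int} turns \eqref{zeq} into
\begin{equation}\label{Yeq}
Y_t+\cA Y=-\eps h+R,
\end{equation}
where
\[
R=\cD\big((\dot X-v)z_y-\mathcal N_y\big)+\big((\dot\theta-\omega)\cD_\theta+\dot\alpha\cD_\alpha+\dot\beta\cD_\beta\big)z .
\]
Because $b=2a$, the weight can be shared between two factors of $z$:
\[
\big\|(Bz^2+\tfrac13z^3)_y\big\|_{0,b}\lesssim\|z\|_{1,a}^2.
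\]
Because $g'$ is Lipschitz, $\|(g(B+z)-g(B))_y\|_{0,b}\lesssim\|z\|_{1,b}$. Therefore
\begin{equation}\label{R}
\|R\|_{-4,b}\lesssim(|\eps|+N)N ,
\end{equation}
and \eqref{par} yields
\begin{equation}\label{e3}
\frac d{dt}\|Y\|_{-3,b}^2+c\|Y\|_{-3,b}^2\lesssim\eps^2+N^4 .
\end{equation}

Let $\mathcal V=\|z\|_{1,a}^2+C_1\|z\|_{0,a}^2+C_2\|Y\|_{-3,b}^2$ with $1\ll C_1\ll C_2$. By \eqref{coer}, $\mathcal V\asymp N^2$. For small $\eta_1$, estimates \eqref{e1}, \eqref{e2} and \eqref{e3} give $\dot{\mathcal V}+c\mathcal V\lesssim\eps^2$. Hence
\begin{equation}\label{Nb}
N+\rho\lesssim\eta e^{-ct}+|\eps|\qquad\text{on }[0,t_*].
\end{equation}

\subsection{The outgoing radiation}
The map $(\alpha,\beta,\theta)\mapsto h$ is Lipschitz into $H^{-4}_b\cap H^{-4}_{-b}$. For $s>0$, the operator $e^{\mp s\cA}$ maps $H^j_{\pm b}$ to $H^{j+1}_{\pm b}$ with norm $O(s^{-1/2}e^{-cs})$. For fixed $\alpha,\beta$ we can therefore define
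\[
Y^+=-\int_0^\infty e^{-s\cA}h(\theta-\omega s)\,ds,\qquad Y^-=\int_{-\infty}^0e^{-s\cA}h(\theta-\omega s)\,ds .
\]
Both solve $(\omega\partial_\theta+\cA)Y^\pm=-h$. They are Lipschitz in $(\alpha,\beta,\theta)$ with values in $H^{-4}_{\pm b}$. By the equation they are bounded in $H^{-1}_{\pm b}$.

We claim that
\begin{equation}\label{res}
Y^+-Y^-=\cD_-\zeta .
\end{equation}
The $n$-th Fourier coefficient of $Y^\pm$ in $\theta$ is, in the sense of distributions,
\[
\frac1{2\pi i}\int_{\im k=\pm b}\frac{\hat h_n(k)\,e^{iky}}{k^3+vk-n\omega}\,dk,\qquad \hat h_n(k)=\frac1{2\pi}\iint e^{-i(ky+n\theta)}h\,dy\,d\theta .
\]
Since $\im(k^3+vk)=\im k\,\big(3(\re k)^2+v-(\im k)^2\big)$, the only pole between the two lines is the real one. For $n\ne0$ it is $k_n$, and $\hat h_n(k_n)=\overline{m_n}$ by \eqref{D}. For $n=0$ it is $k=0$, and $\hat h_0(0)=0$ because $p(0)$ is constant. The residue theorem and \eqref{zeta} now give \eqref{res}.

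Evaluate $Y^\pm$ and $\zeta$ at the parameters at time $t$, and let $r=Y-\eps Y^+$. By \eqref{Yeq},
\[
r_t+\cA r=R+O(|\eps|\rho)\qquad\text{in }H^{-4}_b.
\]
Let $t_0=C\log(1/|\eps|)$ with $C$ large. Let $I\subset[t_0,t_*]$ be any interval of bounded length. By \eqref{par}, \eqref{R} and \eqref{Nb},
\[
\sup_I(N+\rho)\lesssim|\eps|,\qquad \|r\|_{L^\infty(I;H^{-3}_b)}+\|r\|_{L^2(I;H^{-2}_b)}\lesssim\eps^2 .
\]

By \eqref{res},
\[
\cD_-(z-\eps\zeta)=r+\big[\eps Y^-+(\cD_--\cD)z\big].
\]
The operator $\cD_--\cD$ has order three and coefficients $O(\min\{1,e^{\beta y}\})$, so it maps $H^1_b$ to $H^{-2}_{-b}$. The bracket is thus $O(|\eps|)$ in $H^{-2}_{-b}$. Invert $\cD_-$ on each of the two terms in its own space. No element of $\ker\cD_-$ can appear, since nonzero ones are not $O(e^{by})$ at $+\infty$. We obtain $z=\eps\zeta+r_++r_-$ with
\[
\|r_+\|_{L^\infty(I;H^1_b)}+\|r_+\|_{L^2(I;H^2_b)}\lesssim\eps^2,\qquad\|r_-\|_{L^\infty(I;H^2_{-b})}\lesssim|\eps| .
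\]

Define $\ell$ by $e^{b\ell}=|\eps|^{-1/2}$, and let $S=[-\ell,1-\ell]$. On $S$, the profile $B$ and its $y$-derivatives are $O(e^{-\beta\ell})=O(\eps^2)$. Regarding $u$ as a function of $y$, we conclude that
\begin{equation}\label{far}
\|u-\eps\zeta\|_{L^\infty(I;H^1(S))}+\|u-\eps\zeta\|_{L^2(I;H^2(S))}\lesssim|\eps|^{3/2}.
\end{equation}

\subsection{Local mass and energy}
Let $\varphi(y)$ be a translate of a fixed smooth nondecreasing function, equal to $0$ to the left of $S$ and to $1$ to the right of $S$. For $t\ge t_0$ we have $\int\varphi(z^2+z_y^2)\lesssim e^{2a\ell}N^2\lesssim|\eps|^{3/2}$. Hence
\begin{equation}\label{loc}
\int\varphi u^2=24\beta+O(|\eps|),\qquad\int\varphi\,e(u)=-4\beta v+O(|\eps|).
\end{equation}
The local conservation laws of \eqref{pert} are
\begin{align*}
\frac d{dt}\int\varphi u^2&=-\int\varphi'\big(3u_y^2+\dot Xu^2-2uf(u)+2G(u)\big)+\int\varphi'''u^2,\\
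\frac d{dt}\int\varphi\,e(u)&=-\int\varphi'\Big(u_{yy}^2+\tfrac12\big(u_{yy}+f(u)\big)^2-f'(u)u_y^2+\dot Xe(u)\Big)+\frac12\int\varphi'''u_y^2 .
\end{align*}
They are justified by mollification, since $u\in L^2_{loc}(\R_+;H^2_b)$.

Integrate them over one period $I=[t',t'+2\pi/\omega(t')]$. Let $\zeta_0$ be $\zeta$ with $\alpha,\beta$ frozen at time $t'$ and with phase $\theta(t')+\omega(t')(t-t')$. On $I$ these parameters differ from the true ones by $O(|\eps|)$. By Lemma \ref{LA},
\[
\|\zeta-\zeta_0\|_{C^2(S)}\lesssim\sum_{n\ge1}\min\{n^{-5/3},\,|\eps|\ell\,n^{-2/3}\}\lesssim(|\eps|\ell)^{2/3}\lesssim|\eps|^{1/2}.
\]
By this and \eqref{far}, we may replace $u$ by $\eps\zeta_0$, replace $\dot X$ by $v$, and drop the terms containing $f$ or $G$. The total error is $O(|\eps|^{5/2})$.

The mean of $(\partial_y^j\zeta_0)^2$ over $I$ is $2\sum_{n\ge1}k_n^{2j}|A_n|^2$, which does not depend on $y$. Also $\int\varphi'=1$ and $\int\varphi'''=0$. So the increments of the local mass and the local energy over $I$ are
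\[
-\eps^2|I|\sum_{n\ge1}\Lambda_n+O(|\eps|^{5/2})\qquad\text{and}\qquad-\frac{\eps^2|I|}2\sum_{n\ge1}k_n^2\Lambda_n+O(|\eps|^{5/2}).
\]

We add these over at most $O(\eps^{-2})$ periods and use \eqref{loc}. On $[0,t_0]$, and on a final incomplete period, the parameters $\alpha,\beta$ change by $O(\eta+|\eps|t_0)$, by \eqref{Nb}. Thus $(24\beta,-4\beta v)$, as a function of $\tau=\eps^2t$, satisfies the integral form of \eqref{bal} with error $O(\eta+|\eps|^{1/2})$.

The map $(\alpha,\beta)\mapsto(24\beta,-4\beta v)$ is bi-Lipschitz on $\mathcal K$, and the vector field is Lipschitz there. Gronwall's lemma and \eqref{zmass} give \eqref{T1b} on $[0,t_*]$. For small $\eta_0$, it follows that $N<\eta_1$ and that $(\alpha,\beta)$ stays in the interior of $\mathcal K$. Hence $t_*=\tau_1\eps^{-2}$, and \eqref{T1a} and \eqref{T1b} are proved.

\subsection{Distance to the initial breather}
The energy inequality gives
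\[
\tfrac12\|z_y\|_{L^2}^2\le E[B_{\alpha_0,\beta_0}]-E[B]+C\|z\|_{L^2}^2+O(\eta+|\eps|).
\]
With \eqref{T1b}, this proves the upper bound in \eqref{T1c}.

For the lower bound, let $\tilde B\in\mathcal O$ be centered at $y=y_0$. If $y_0$ stays bounded, then $\int z\tilde B\to0$ by \eqref{T1a}. If $|y_0|\to\infty$, then $\int B\tilde B\to0$. Also $\|z\|_{L^2}\le\|B\|_{L^2}$, since $\bar\beta>\frac34\beta_0$. In both cases $\int u\tilde B\le24(\bar\beta\beta_0)^{1/2}+o(1)$. Therefore
\[
\|u-\tilde B\|_{L^2}^2\ge48\beta_0-48(\bar\beta\beta_0)^{1/2}-o(1)\ge24(\beta_0-\bar\beta)-o(1).
\]
This completes the proof of Theorem \ref{T1}.\qed

\section{The perturbation with absolute value}\label{S5}

In this section $g(u)=\frac12|u|u$ and $n\ge1$. We write $k=k_n$, $\mu=ik$ and $\nu=(k+n\alpha)/\beta$.

\subsection{Reduction to the zeros of the breather}

\begin{lemma}\label{Lnod}
For even $n$, $m_n=0$. For odd $n$,
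\[
|m_n|=\frac{4\omega}\pi\Big|\int_{-\beta}^\beta\mathcal E(\sigma)Q(\sigma)\,d\sigma\Big|,
\]
where
\[
\mathcal E=\Big(\frac{\beta+\sigma}{\beta-\sigma}\Big)^{i\nu/2}\Big(\frac{\alpha+i\sigma}{\alpha-i\sigma}\Big)^{n/2},\qquad Q=6\sigma^2-4ik\sigma-k^2+\alpha^2-\beta^2 .
\]
\end{lemma}

\begin{proof}
We have $e^\xi=e^{i(ky+n\theta)}$, so $\psi$ is defined on the cylinder $(y,\theta)\in\R\times\R/2\pi\mathbb Z$. Integrating by parts and using \eqref{adj},
\[
m_n=\frac\omega{4\pi}\iint\sgn(B)\,(\psi_t+\psi_{xxx})\,dx\,dt ,
\]
with the integral taken over this cylinder. The form
\[
\Omega=\psi\,dx-\psi_{xx}\,dt-\mu^{-2}d\psi_x
\]
satisfies $d\Omega=(\psi_t+\psi_{xxx})\,dt\wedge dx$. It decays exponentially as $|y|\to\infty$, because it vanishes when $\psi$ is a constant multiple of $e^\xi$.

Put $\sigma=\beta\tanh\beta y$. The zeros of $B$ are given by $\alpha\cot\vartheta=\sigma$. They form the curve
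\[
\mathcal Z=\{\vartheta=\tfrac\pi2-\arctan(\sigma/\alpha)\}
\]
and its shift by $\pi$ in $\theta$. These two curves cut the cylinder into the strips $B>0$ and $B<0$. The shift multiplies $\Omega$ by $(-1)^n$. By Stokes' theorem,
\[
|m_n|=\frac\omega{2\pi}\big(1-(-1)^n\big)\Big|\int_{\mathcal Z}\Omega\Big| .
\]

On $\mathcal Z$ we have $\psi_{xx}=\mu^2\psi$, so there
\[
\Omega=-\mu^{-1}e^\xi\,dp+d\big(\psi/\mu-\psi_x/\mu^2\big).
\]
The exact term integrates to zero. On $\mathcal Z$ we also have $e^\xi=(-i)^n\mathcal E$, and \eqref{p} becomes
\[
p=\frac{\alpha^2+\sigma^2}K(\mu^2-2\mu\sigma+K)^2+\frac{\beta^2-\sigma^2}K(\mu^2-2\mu\sigma-K)^2 .
\]
Hence $dp=-4\mu Q\,d\sigma$, and the lemma follows.
\end{proof}

\begin{remark}
For the Gardner perturbation $g=\frac12u^2$ the factor $\sgn(B)$ is absent. The same argument then gives $m_n=0$ for all $n$, as integrability predicts.
\end{remark}

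\subsection{High harmonics}

\begin{lemma}\label{Lasy}
There is an absolute constant $c_0>0$ such that, for odd $n$,
\begin{equation}\label{asy}
|m_n|=\frac{8\omega}\pi\,k^3e^{-\pi\nu/2}\big(c_0+o(1)\big)\qquad\text{as }k^2/K\to\infty,
\end{equation}
uniformly in $\alpha,\beta>0$.
\end{lemma}

\begin{proof}
The substitution $\sigma\mapsto-\sigma$ conjugates $\mathcal EQ$, so the integral in Lemma \ref{Lnod} equals $2\re\int_0^\beta\mathcal EQ\,d\sigma$. The function $\mathcal E$ is holomorphic and bounded in the open first quadrant. It tends to $i^ne^{-\pi\nu/2}$ at infinity. Since $2n\alpha K=k^3+vk$,
\[
\frac{\mathcal E'}{\mathcal E}=\frac{ik\,(k^2+2\sigma^2+\beta^2-\alpha^2)}{2(\alpha^2+\sigma^2)(\beta^2-\sigma^2)} .
\]
Deform $[0,\beta]$ into the segment $[0,ik]$, the quarter circle from $ik$ to $k$, and the segment from $k$ to $\beta$. On $[0,i\alpha]$ the function $\mathcal EQ$ is real, so this piece does not contribute to the real part.

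On the rest of the contour put $\sigma=k/w$, and let $\varkappa=1+(\beta^2-\alpha^2)/k^2$. Then $\mathcal E=i^ne^{-\pi\nu/2}e^{i\Theta(w)}$, where
\[
\Theta(0)=0,\qquad\Theta'(w)=\frac{1+\varkappa w^2/2}{(1+\alpha^2w^2/k^2)(1-\beta^2w^2/k^2)} .
\]
As $n$ is odd, we get
\[
|m_n|=\frac{8\omega}\pi k^3e^{-\pi\nu/2}\,\Big|\im\int e^{i\Theta(w)}\big(6w^{-4}-4iw^{-3}-\varkappa w^{-2}\big)\,dw\Big| .
\]
The path runs from $-ik/\alpha$ to $-i$, along the unit circle to $1$, and then to $k/\beta$.

As $k^2/K\to\infty$, we have $\Theta\to w+w^3/6$ locally uniformly. On the real segment $|e^{i\Theta}|=1$. On the imaginary segment $|e^{i\Theta(-ir)}|$ decreases for $r\ge2$. So $e^{i\Theta}$ is uniformly bounded on the path. By dominated convergence the integral tends to
\[
\mathcal I=\int_{-i\infty}^{+\infty}e^{i(w+w^3/6)}\big(6w^{-4}-4iw^{-3}-w^{-2}\big)\,dw .
\]

It remains to show that $c_0=|\im\mathcal I|$ is not zero. Rotate the real ray to $\arg w=\pi/6$ and subtract the derivative of $e^{i(w+w^3/6)}(iw^{-2}-2w^{-3})$. This gives
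\[
\mathcal I=\int e^{i(w+w^3/6)}\Big(\frac12+\frac iw\Big)dw=i\sum_{j\ge0}\frac{1-j/2}{j!}\int e^{iw^3/6}(iw)^j\,\frac{dw}w .
\]
The last integral equals $2\pi i/3$ for $j=0$, and $\frac13(e^{2\pi ij/3}-1)6^{j/3}\Gamma(j/3)$ for $j\ge1$. Therefore
\[
4\im\mathcal I=\sum_{j\ge1,\ 3\nmid j}(j-2)s_j,\qquad s_j=\frac{6^{j/3}\Gamma(j/3)}{j!}.
\]
For $j\ge4$, the ratio of the terms with indices $j+3$ and $j$ is $\frac{2j}{(j-2)(j+2)(j+3)}<\frac1{10}$. Also $s_4=s_1/12$, $s_5=s_2/15$ and $s_2<s_1$. Hence
\[
4\im\mathcal I\le-s_1+\frac{10}9\Big(\frac{s_1}6+\frac{s_2}5\Big)<0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Lemma \ref{Lasy} gives $\Lambda>0$. By Lemma \ref{Lode}, a solution of \eqref{ode} stays in the region
\[
0<\alpha\le\alpha_0,\qquad\beta_0^3/(\alpha_0^2+\beta_0^2)\le\beta\le\beta_0.
\]
Fix a large $k_*$. Throughout this region, at least $c/\omega$ odd integers $n$ have $k_n\in[k_*,2k_*]$. For these $n$, the number $n\alpha=(k_n^3+vk_n)/(2K)$ is bounded, and so is $\nu$. By \eqref{asy}, each of them has $\Lambda_n\ge c\omega^2$.

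Thus $\Lambda\ge c\alpha$. Since $k_n^2+\beta^2-\alpha^2\ge\beta^2$, system \eqref{ode} gives $d\alpha/d\tau\le-c<0$. Hence $\tau_*<\infty$, and by maximality $\bar\alpha\to0$. The remaining claims are in Lemma \ref{Lode}.
\end{proof}

\begin{remark}
For $g=|u|^{q-1}u/q$, the coefficient $m_n$ is holomorphic in $q$ for $\re q>1$. For large odd $n$ it is nonzero at $q=2$. So for each $(\alpha,\beta)$ we have $\Lambda>0$ for all $q\ge2$ outside a discrete set.
\end{remark}

\begin{remark}
By \eqref{asy}, the rates carry the factor $e^{-\pi\nu}\le e^{-3\pi\alpha/\beta}$. For the breather $B_{1.3,1}$ simulated in \cite{HRSY}, this factor is below $10^{-5}$, which suggests why no steady loss of mass was seen there. This comparison is only heuristic: that breather moves to the left, and $\eps=0.1$ need not be small enough for our theorems.
\end{remark}

\section{Non-existence of exact breathers}\label{S6}

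We prove Theorem \ref{T3} by contradiction. Fix $n$ with $m_n\ne0$. Suppose there are solutions $u_j$, with parameters $0\ne\eps_j\to0$, periods $T_j\le T_1$ and shifts $L_j$, such that $u_j\to B_{\alpha,\beta}$ in $C([0,T_1];H^1)$.

\smallskip
{\it The resonant wave number.} Passing to multiples of the periods, we may assume $T_j\in[T_1/2,T_1]$. The $L_j$ are bounded, since $B_{\alpha,\beta}(\cdot,T_j)-B_{\alpha,\beta}(\cdot-L_j,0)\to0$ in $L^2$. Along a subsequence $(T_j,L_j)\to(T,L)$, and $B_{\alpha,\beta}(x,T)=B_{\alpha,\beta}(x-L,0)$.

Comparing the two sides as $x\to+\infty$ gives $L=vT$ and $\omega T=2\pi l$ for an integer $l\ge1$. Since $3k_n^2+v>0$, there are real $\kappa_j\to k_n$ with
\begin{equation}\label{kap}
\kappa_j^3T_j+\kappa_jL_j=2\pi nl .
\end{equation}

{\it Localization.} Let $\chi\in C_c^\infty$ equal $1$ near $0$, and let $\varrho_\delta$ be a mollifier in $x$. Set
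\[
\sqrt6\,q_j=\chi\Big(\frac{x-L_jt/T_j}{\lambda}\Big)\,(\varrho_\delta*u_j),\qquad d_j=\partial_tq_j+\partial_x^3q_j+6q_j^2\partial_xq_j .
\]
The function $q_j$ has the same periodicity as $u_j$. For fixed $\delta$, the terms of $d_j$ containing derivatives of $\chi$ are $O(\lambda^{-1/2})$ in $L^1_x$. Moreover, $u_j^2\partial_xu_j$ and $g(u_j)_x$ belong to $C(\R;L^1)$. Taking $\delta=\delta_j$ small and then $\lambda=\lambda_j$ large, we arrange that
\begin{equation}\label{dj}
\sup_t\big\|\sqrt6\,d_j+\eps_jg(u_j)_x\big\|_{L^1}\le\eps_j^2,\qquad\sqrt6\,q_j\to B_{\alpha,\beta}\ \text{ in }C([0,T_1];H^1).
\end{equation}

{\it The scattering matrix.} Let $U_j,V_j$ be the Lax matrices of $q_j$ at $\mu=i\kappa_j$. Let $\Phi_j\in SU(2)$ solve $\partial_x\Phi_j=U_j\Phi_j$ and equal $e^{i(\kappa_jx+\kappa_j^3t)\sigma_3/2}$ to the left of the support of $q_j$. To the right of the support,
\[
\Phi_j=e^{i(\kappa_jx+\kappa_j^3t)\sigma_3/2}S_j(t).
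\]
By \eqref{kap} we have $\Phi_j(x+L_j,t+T_j)=(-1)^{nl}\Phi_j(x,t)$, and therefore $S_j(T_j)=S_j(0)$.

Identity \eqref{zc} gives
\begin{equation}\label{H}
\partial_t\Phi_j=V_j\Phi_j+\Phi_jH_j,\qquad H_j(x,t)=\int_{-\infty}^xd_j\,\Phi_j^{-1}J\Phi_j\,dx'=O(|\eps_j|).
\end{equation}
In particular $\dot S_j=S_jH_j(+\infty,t)$, so $S_j(t)=S_j(0)+O(|\eps_j|)$ on $[0,T_j]$. Integrating over one period gives $\int_0^{T_j}H_j(+\infty,t)\,dt=O(\eps_j^2)$. Since $\det\Phi_j=1$, we have $\Phi_j^{-1}J\Phi_j=J\Phi_j^\top\Phi_j$. Using \eqref{dj} and dividing by $\eps_j$, we find
\begin{equation}\label{mel}
\int_0^{T_j}\!\!\int_\R g(u_j)_x\,\Phi_j^\top\Phi_j\,dx\,dt=O(|\eps_j|).
\end{equation}

{\it Passing to the limit.} The matrices $\Phi_j$ and $\partial_x\Phi_j$ are uniformly bounded. By \eqref{H}, $\partial_t\Phi_j$ is bounded in $L^\infty_tH^{-1}_{loc}$. So a subsequence converges locally uniformly on $\R\times[0,T_1]$, and then so does $\partial_x\Phi_j=U_j\Phi_j$. This suffices to pass to the limit in \eqref{H} in the sense of distributions.

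The limit $\Phi\in SU(2)$ solves both Lax equations of $B_{\alpha,\beta}$ at $\mu=ik_n$. Hence the solution in Lemma \ref{Lpsi} is $\phi=\Phi\mathbf c$ for a constant vector $\mathbf c$, and $\psi=\mathbf c^\top\Phi^\top\Phi\,\mathbf c$. Since $g(u_j)_x\to g(B_{\alpha,\beta})_x$ in $C([0,T_1];L^1)$, the limit of \eqref{mel} gives
\[
0=\int_0^T\!\!\int_\R g(B_{\alpha,\beta})_x\,\psi\,dx\,dt=T\,m_n .
\]
This contradicts $m_n\neq0$.\qed

\section{Conclusions}

The robustness observed numerically in \cite{HRSY} holds for every right-moving mKdV breather and every sufficiently small perturbation \eqref{pert}, up to times of order $\eps^{-2}$. On that scale the parameters and the radiated mass are given by \eqref{ode}. For the symmetric perturbation $\eps|u|u_x$ the breather is only metastable: it radiates at a positive rate and drifts toward the double pole limit. No mKdV breather, of any velocity, continues to an exact breather of that equation.

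Three questions are not settled here. We have not justified \eqref{ode} for standing or left-moving breathers, where exponential weights give no decay. We have not followed the solution past $\tau_*$, where we expect it to split into two solitons of opposite signs. Finally, Theorem \ref{T3} does not exclude breathers far from the mKdV family, or breathers whose periods tend to infinity as $\eps\to0$.

\end{document}
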